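\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}

\newcommand{\nf}{\mathit{not}\,}
\newcommand{\lar}{\leftarrow}
\newcommand{\seq}{\Rightarrow}
\newcommand{\pl}{\mathit{pl}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}

\title{Strong Equivalence Without Lemmas:\\
Nested Expressions and Tree-like Monotone Proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sequent is monotone if it contains no negation, and a proof is tree-like
if none of its lines is used twice. Atserias, Galesi and Pudl\'ak showed
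that a proof of a monotone sequent in Gentzen's calculus LK can be made
monotone at quasipolynomial cost. The cost was later reduced to a
polynomial, but only for proofs that reuse lines, and the tree-like case
was left open. This note settles it: the tree-like monotone sequent
calculus polynomially simulates LK on monotone sequents. Turner's SE-models
identify the problem with one about
logic programs with nested expressions. Thus any classical proof that two
such programs have the same SE-models can be converted, in polynomial time,
into tree-like derivations of each program from the other in which every
line is a rule. It also follows that rewriting by the laws of distributive
lattices simulates LK, that the pigeonhole principle has tree-like monotone
proofs of polynomial size, and that cuts can be removed at polynomial cost
from deep inference proofs with cocontraction.
\end{abstract}

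\section{Introduction}\label{sec:intro}

A sequent is ``monotone'' if it is written without negation, and a proof is
``tree-like'' if each of its lines serves as a premise at most once. If a
monotone sequent has a short classical proof, must it have a short proof
that is both monotone and tree-like? The question matters because such a
proof can be carried out as a chain of local replacements inside a single
formula. This is how one simplifies a logic program, and it is also how
proofs are written in deep inference.

Atserias, Galesi and Pudl\'ak \cite{agp02} showed that an LK proof of
size~$s$ of a monotone sequent yields a monotone proof, which can be taken
tree-like, of size $s^{O(\log s)}$. They also showed that suitable formulas
for the threshold functions would give a polynomial bound. Such formulas
were supplied by Je\v{r}\'abek \cite{jer11} together with Buss, Kabanets,
Kolokolova and Kouck\'y \cite{bkkk20}. The resulting proofs reuse lines
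heavily, however, and this work left open whether \emph{tree-like} monotone
proofs polynomially simulate LK (see \cite{bkkk20}). To our knowledge the
quasipolynomial bound has not been improved. The same bound appears in deep
inference as the cost of eliminating cuts \cite{jer09,bggp16}.

The current note gives a polynomial simulation. We apply it to logic programs using
Turner's characterization of strong equivalence \cite{tur03}. There a
program is evaluated on a pair $(X,Y)$: the set $Y$ is a guess that decides
every negation, and what remains, the reduct, is a set of monotone
implications about~$X$. We use this to show that deriving strong
equivalence within the language of rules is the same problem as finding
monotone proofs. The simulation removes the negations from a classical proof in a
similar way, relative to a guess. This time the guess consists of just two
numbers, so every guess can be tried.

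Several ingredients are borrowed. Expressing negations through threshold
functions goes back to Fischer \cite{fis75} and Berkowitz \cite{ber82}. Its
use in proofs, and the idea of proving facts about threshold formulas from
the same facts about smaller ones, are due to \cite{agp02}. Our arrangement
of the variables is that of Leighton's columnsort \cite{lei85}. What is new
is the use of this arrangement to reduce proofs about $n$ variables to
proofs about roughly $n^{2/3}$ variables. That recursion is shallow enough
to be unfolded into a tree.

Section~\ref{sec:lp} reviews nested programs and SE-models, and
Section~\ref{sec:calculi} defines the calculi. Section~\ref{sec:se} states
the simulation theorems for programs and for monotone sequents, and relates
them. Section~\ref{sec:mono} proves the theorem on monotone sequents.
Section~\ref{sec:use} applies it to equivalent transformations, and
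Section~\ref{sec:compare} compares the construction with earlier ones.

\section{Nested Programs and SE-Models}\label{sec:lp}

We follow \cite{ltt99,tur03}, restricting attention to finite programs
without classical negation.

\subsection{Syntax}

\emph{Nested formulas} are formed from atoms and the constants $\top,\bot$
by means of $\nf\!$, $\wedge$ and $\vee$. (The last two are usually written
as comma and semicolon.) A \emph{rule} has the form $F\lar G$, with $F$ and
$G$ nested formulas. A \emph{program} is a finite set of rules.

\subsection{Semantics}

A set $Y$ of atoms satisfies formulas, rules and programs as in classical
logic, with $\nf$ read as negation. The \emph{reduct} $F^Y$ results from
$F$ when each maximal subformula $\nf K$ is replaced by its truth value
in~$Y$. The reduct $P^Y$ of a program is formed rule by rule, and $Y$ is an
\emph{answer set} for $P$ if it is a minimal set satisfying~$P^Y$. Programs
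$P$ and $Q$ are \emph{strongly equivalent} if $P\cup R$ and $Q\cup R$ have
the same answer sets for every program~$R$ \cite{lpv01}.

An \emph{SE-model} of $P$ is a pair $(X,Y)$ with $X\subseteq Y$,
$Y\models P$ and $X\models P^Y$.

\begin{fact}[\cite{tur03}]\label{f:se}
Two programs are strongly equivalent iff their SE-models coincide.
\end{fact}

SE-models have a simple classical encoding \cite{ptw01,lin02,tur03}. Let
$F^t$ be $F$ with $\nf$ changed to $\neg$. Let $F^h$ be $F^t$ with every
atom $p$ outside the scope of $\neg$ changed to a new atom~$p'$. Let
$\pl(P)$ consist of the formulas
\[
 \neg G^t\vee F^t,\qquad \neg G^h\vee F^h,\qquad \neg p'\vee p,
\]
for all rules $F\lar G$ of $P$ and all atoms $p$ under consideration. If
the unprimed atoms describe $Y$ and the primed atoms describe $X$, then the
models of $\pl(P)$ are exactly the SE-models of~$P$.

Say that $P$ \emph{entails} $F\lar G$ if every SE-model of $P$ is an
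SE-model of this rule. Whenever $(X,Y)$ is an SE-model of $P$, so is
$(Y,Y)$. Hence $P$ entails $F\lar G$ iff
\begin{equation}\label{enc}
 \pl(P),\ G^h\ \seq\ F^h
\end{equation}
is classically valid. By Fact~\ref{f:se}, two programs are strongly
equivalent iff each entails all rules of the other.

\section{Sequent Calculi}\label{sec:calculi}

\subsection{Classical and monotone proofs}

A \emph{sequent} $\Gamma\seq\Delta$ is a pair of finite sets of formulas.
The calculus LK has the axioms $A\seq A$, $\ \seq\top$ and $\bot\seq\ $,
and the following rules.
\[
\frac{\Gamma\seq\Delta}{\Gamma,\Gamma'\seq\Delta,\Delta'}\;(\text{weakening})
\qquad
\frac{\Gamma\seq A,\Delta\qquad\Gamma,A\seq\Delta}{\Gamma\seq\Delta}\;(\text{cut})
\]
\[
\frac{\Gamma,A,B\seq\Delta}{\Gamma,A\wedge B\seq\Delta}\;(\wedge\text{L})
\qquad
\frac{\Gamma\seq A,\Delta\qquad\Gamma\seq B,\Delta}{\Gamma\seq A\wedge B,\Delta}\;(\wedge\text{R})
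\]
\[
\frac{\Gamma,A\seq\Delta\qquad\Gamma,B\seq\Delta}{\Gamma,A\vee B\seq\Delta}\;(\vee\text{L})
\qquad
\frac{\Gamma\seq A,B,\Delta}{\Gamma\seq A\vee B,\Delta}\;(\vee\text{R})
\]
\[
\frac{\Gamma\seq A,\Delta}{\Gamma,\neg A\seq\Delta}\;(\neg\text{L})
\qquad
\frac{\Gamma,A\seq\Delta}{\Gamma\seq\neg A,\Delta}\;(\neg\text{R})
\]
The \emph{monotone} calculus MLK is LK restricted to formulas
without~$\neg$.

A \emph{derivation} from a set $\HH$ of sequents is a list of sequents,
each an axiom, a member of $\HH$, or a consequence of earlier lines by a
rule. It is a \emph{proof} if $\HH$ is empty. It is \emph{tree-like} if no
line is used as a premise more than once. (A member of $\HH$ may be written
on many lines.) Its \emph{size} is its number of symbols. Uses of weakening
will mostly go unmentioned.

\begin{fact}[\cite{kra94}]\label{f:tree}
An LK derivation can be made tree-like in polynomial time.
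\end{fact}

This is usually stated for proofs. For a derivation from $\HH$, put the
formula $\neg\bigwedge\Gamma\vee\bigvee\Delta$ on the left of every line,
for each member $\Gamma\seq\Delta$ of $\HH$. Make the resulting proof
tree-like, and cut these formulas away at the end.

\subsection{Derivations of rules}

A sequent of nested formulas can be read as the rule
$\bigvee\Delta\lar\bigwedge\Gamma$. Conversely, we identify the rule
$F\lar G$ with $G\seq F$. Let NLK be LK written with $\nf$ for $\neg$,
subject to one restriction: \emph{in $(\neg\mathrm{R})$, every member of
$\Delta$ must begin with}~$\nf\!$. The restriction blocks $\ \seq p,\nf p$
but allows $\ \seq\nf p,\nf\nf p$. That this weak excluded middle suffices
for nested programs was shown by de Jongh and Hendriks \cite{djh03}.

From $\Gamma\seq\Delta$ one can derive in NLK its \emph{contrapositive}
\[
 \{\nf A: A\in\Delta\}\seq\{\nf A:A\in\Gamma\},
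\]
by applying $(\neg\mathrm{L})$ until the right side is empty, and then
$(\neg\mathrm{R})$.

For example, take the rules $F\lar\nf G$, $\,G\lar\nf F$ and
$\bot\lar F\wedge G$. The last gives $F,G\seq\ $, whose contrapositive is
$\ \seq\nf F,\nf G$. Two cuts with the other rules give $\ \seq F,G$.

\section{Deriving Strong Equivalence}\label{sec:se}

A classical proof of (\ref{enc}) may negate the primed atoms, and no nested
formula expresses such a negation. It may also reuse lines. Neither freedom
saves more than a polynomial.

\begin{theorem}\label{t:se}
An LK proof of \textup{(\ref{enc})} can be converted in polynomial time
into a tree-like NLK derivation of $G\seq F$ from~$P$. Conversely, any NLK
derivation of $G\seq F$ from $P$ can be converted in polynomial time into
an LK proof of \textup{(\ref{enc})}.
\end{theorem}

We obtain this from the following theorem, which is proved in
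Section~\ref{sec:mono}.

\begin{theorem}\label{t:mono}
Let $\HH$ be a finite set of monotone sequents. An LK derivation of a
monotone sequent from $\HH$ can be converted in polynomial time into a
tree-like MLK derivation of that sequent from~$\HH$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:se}]
For each subformula $H$ of $P$, $F$ or $G$, take a new variable~$e_H$. Let
$H^\circ$ be $H$ with each maximal subformula $\nf K$ replaced by~$e_K$.
This is the reduct of $H$ with the guess left as a variable, and it is
monotone. Let $\HH$ contain the following monotone sequents, for the
subformulas and rules indicated.
\[
\begin{array}{ll}
H=p: & p,e_p\seq\\
H=\top: & e_H\seq\\
H=\bot: & \seq e_H\\
H=\nf K: & \seq e_K,e_H\qquad e_K,e_H\seq\\
H=K\wedge L: & e_K\seq e_H\qquad e_L\seq e_H\qquad e_H\seq e_K,e_L\\
H=K\vee L: & e_H\seq e_K\qquad e_H\seq e_L\qquad e_K,e_L\seq e_H\\
(K\lar L)\in P:\quad & L^\circ\seq K^\circ\qquad e_K\seq e_L
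\end{array}
\]

Let $\theta$ simultaneously substitute $p$ for $p'$ and $\neg e_p$ for~$p$.
By induction on $H$, LK has polynomial-size derivations from $\HH$ showing
that $e_H$ is equivalent to $\neg H^t\theta$, and hence that $H^\circ$ is
equivalent to $H^h\theta$. So every member of $\pl(P)\theta$ has such a
derivation, by the first and last rows of the table. Applying $\theta$ to
the given proof of (\ref{enc}), we obtain an LK derivation of
$G^\circ\seq F^\circ$ from~$\HH$. By Theorem~\ref{t:mono} we can make it
monotone and tree-like.

Now substitute $\nf H$ for each $e_H$. The last line becomes $G\seq F$.
Each member of $\HH$ becomes one of the following:
\begin{itemize}
\item a rule of $P$;
\item a sequent $A,\nf A\seq\ $, which follows from an axiom by
 $(\neg\mathrm{L})$;
\item the contrapositive of a rule of $P$, of an axiom, or of one of
 \[
 K,\nf K\seq\ ,\quad K\wedge L\seq K,\quad K\wedge L\seq L,\quad
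 K,L\seq K\wedge L,
 \]
 \[
 K\seq K\vee L,\quad L\seq K\vee L,\quad K\vee L\seq K,L.
 \]
\end{itemize}
Each of these has a tree-like NLK derivation from $P$ with a bounded number
of lines. This proves the first claim.

For the converse, replace by $\top$ any atom that does not occur in $P$,
$F$ or~$G$. For each line $\Gamma\seq\Delta$ we prove both
$\pl(P),\Gamma^t\seq\Delta^t$ and $\pl(P),\Gamma^h\seq\Delta^h$. The first
is obtained by copying the derivation. The same works for the second,
except at the negation rules. There we use the sequents
$\pl(P),H^h\seq H^t$, which have polynomial-size proofs by induction
on~$H$. For $(\neg\mathrm{L})$, cut with this sequent for $H=A$ and use
$(\nf A)^h=\neg A^t$. For $(\neg\mathrm{R})$, the right side of the
conclusion has the same $h$- and $t$-versions. So the $h$-version of the
conclusion follows from its $t$-version, by cuts with these sequents for
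$H\in\Gamma$.
\end{proof}

The monotone problem cannot be avoided here, because the reduct of a proof
is a monotone proof.

\begin{proposition}\label{p:reduct}
A tree-like NLK proof of a sequent without $\nf$ can be converted in
polynomial time into a tree-like MLK proof of it.
\end{proposition}

\begin{proof}
Let $Y$ be the set of all atoms in the proof, and replace every formula $A$
by~$A^Y$. If $Y\not\models A$, then the monotone formula $A^Y$ is false
when all atoms are true. In that case $A^Y\seq\ $ has a tree-like MLK proof
of polynomial size, by induction on~$A^Y$.

Only the negation rules need repair. In $(\neg\mathrm{L})$, if $Y\models A$
then the conclusion has $\bot$ on the left. Otherwise we cut with
$A^Y\seq\ $. In $(\neg\mathrm{R})$, the right side of the conclusion now
consists of constants, and we are done if one of them is~$\top$. Otherwise,
since the original conclusion is classically valid, some $B\in\Gamma$ is
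false in~$Y$, and we use $B^Y\seq\ $.
\end{proof}

Thus Theorem~\ref{t:se} for the empty program already implies
Theorem~\ref{t:mono} for empty~$\HH$.

\section{Tree-like Proofs of Monotone Sequents}\label{sec:mono}

\subsection{Threshold formulas}

If $\bB$ is a list of formulas, $\bB[i/A]$ denotes $\bB$ with its $i$th
entry replaced by~$A$. We rely on the following result. It is the
hypothesis of the conditional simulation in \cite{agp02}. Je\v{r}\'abek
\cite{jer11} derived it by formalizing the sorting network of \cite{aks83}
under an assumption about expanders, and that assumption was proved in
\cite{bkkk20}.

\begin{fact}[\cite{jer11,bkkk20}]\label{f:thr}
In time polynomial in $m$ one can construct monotone formulas
$T_0,\dots,T_{m+1}$ in the variables $\bx=x_1,\dots,x_m$, together with LK
proofs of $\ \seq T_0$, of $T_{m+1}\seq\ $, and of
\begin{equation}\label{up}
 T_k(\bx[i/\bot])\seq T_{k+1}(\bx[i/\top])
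 \qquad(1\le i\le m,\ 0\le k\le m).
\end{equation}
\end{fact}

The formula $T_k$ says that at least $k$ of its arguments are true. The
value of $m$ will be clear from the argument list. We redefine $T_k$ to be
$\top$ for all $k\le0$ and $\bot$ for all $k>m$. The sequents (\ref{up})
still have LK proofs constructible in polynomial time.

We need one more family of sequents. Let $0\le d\le m$. Let $\bu$ and $\bv$
be lists of length $m$ that contain the same $m-d$ variables, each exactly
once and in any order. The other $d$ entries are $\top$ in $\bu$ and $\bot$
in~$\bv$. Consider
\begin{equation}\label{down}
 T_{k+d}(\bu)\seq T_k(\bv)\qquad(1\le k\le m-d).
\end{equation}
We call (\ref{up}) and (\ref{down}) the \emph{basic sequents of order~$m$}.
An \emph{instance} of one is obtained by substituting monotone formulas for
its variables.

We start with two lemmas about monotone formulas and basic sequents.

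\begin{lemma}\label{l:mon}
Let $A$ be a monotone formula, and let $\bB,\bC$ be lists of monotone
formulas to be substituted for its variables. One can construct in
polynomial time a tree-like MLK derivation of
$\Gamma,A(\bB)\seq A(\bC),\Delta$ from the sequents
$\Gamma,B_i\seq C_i,\Delta$. In particular, one can so construct tree-like
MLK proofs of
\begin{equation}\label{split}
 A(\bB)\seq B_i,\,A(\bB[i/\bot])
 \qquad\text{and}\qquad
 B_i,\,A(\bB[i/\top])\seq A(\bB).
\end{equation}
\end{lemma}

\begin{proof}
Use induction on $A$. The sequent for a conjunction or disjunction follows
by a bounded number of inferences from the sequents for its two parts, each
used once. For (\ref{split}), take $\Delta=\{B_i\}$ in the first case and
$\Gamma=\{B_i\}$ in the second. All hypotheses are then weakenings of
axioms.
\end{proof}

\begin{lemma}\label{l:basic}
An LK proof of any given basic sequent of order $m$ can be constructed in
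time polynomial in~$m$.
\end{lemma}

\begin{proof}
Only (\ref{down}) remains to be treated. Call its variables
$p_1,\dots,p_{m-d}$. For $0\le j\le m-d$, let $\bu^j$ be $\bu$ with $\top$
in place of all $p_l$ with $l>j$, and let $\bv^j$ be $\bv$ with $\bot$ in
place of these variables. We prove
\[
 I(j,k):\qquad T_{k+m-j}(\bu^j)\seq T_k(\bv^j)
\]
by induction on $j$. The sequent (\ref{down}) is $I(m-d,k)$.

If $k\le0$ the right side is $\top$, and if $k>j$ the left side is~$\bot$.
This covers $j=0$. Assume $1\le k\le j$, and write $p$ for $p_j$ and $l$
for $k+m-j$. By Lemma~\ref{l:mon}, $I(j-1,k-1)$ and (\ref{up}), in that
order, each of the formulas
\[
 T_l(\bu^j),\qquad T_l(\bu^{j-1}),\qquad T_{k-1}(\bv^{j-1}),\qquad
 T_k(\bv^j[p:=\top])
\]
implies the next. With (\ref{split}) this gives
$p,T_l(\bu^j)\seq T_k(\bv^j)$. By (\ref{up}), $I(j-1,k)$ and
Lemma~\ref{l:mon}, each of the formulas
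\[
 T_l(\bu^j[p:=\bot]),\qquad T_{l+1}(\bu^{j-1}),\qquad T_k(\bv^{j-1}),\qquad
 T_k(\bv^j)
\]
implies the next. With (\ref{split}) this gives
$T_l(\bu^j)\seq p,T_k(\bv^j)$. A cut on $p$ yields $I(j,k)$.

There are $O(m^2)$ sequents $I(j,k)$ to prove, and in LK we are free to
reuse them.
\end{proof}

\subsection{Negation relative to a guess}

Fix $q\ge2$ and put $r=q^2$. In this subsection, \emph{derivable} refers to
tree-like MLK derivations that may use instances of basic sequents of order
$r$ as hypotheses. Two observations will be used repeatedly.

First, let $A_0=\top$ and $A_{r+1}=\bot$. Then $\Gamma\seq\Delta$ follows
by cuts from the sequents
\[
 \Gamma,A_k\seq A_{k+1},\Delta\qquad(0\le k\le r),
\]
each used once. We call this \emph{chaining}.

Second, for every list $\bB$ of $r$ monotone formulas, the sequent
\begin{equation}\label{sorted}
 T_l(\bB)\seq T_k(\bB)\qquad(l\ge k)
\end{equation}
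is derivable in polynomial size. This is trivial if $k\le0$ or $l>r$.
Otherwise, use Lemma~\ref{l:mon} to replace the first $l-k$ entries of
$\bB$ by $\top$, then (\ref{down}) to turn these entries into $\bot$, and
then Lemma~\ref{l:mon} to restore them.

\medskip\noindent
\emph{Definition of complement.}
A \emph{guess} $g$ is a pair $(\Gamma_g,\Delta_g)$ of finite sets of
monotone formulas, thought of as true and false respectively. We write
$\Gamma\seq_g\Delta$ for $\Gamma_g,\Gamma\seq\Delta,\Delta_g$. A
\emph{$g$-complement} of a monotone formula $B$ is a monotone formula
$\overline B$, together with derivations of
\[
 \seq_g B,\overline B\qquad\text{and}\qquad B,\overline B\seq_g\ .
\]
Its size includes the size of these derivations.

\medskip
If $\ \seq_g B$ is derivable, then $\bot$ is a $g$-complement of~$B$. If
$B\seq_g\ $ is derivable, then $\top$ is.

\begin{lemma}\label{l:inv}
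Let $\bB$ be a list of $r$ monotone formulas. Given $g$-complements of
$T_1(\bB),\dots,T_r(\bB)$, one can construct $g$-complements of
$B_1,\dots,B_r$ in polynomial time.
\end{lemma}

\begin{proof}
Write $C_k$ for $T_k(\bB)$, and give $C_{r+1}=\bot$ the complement~$\top$.
Put
\[
 \overline{B_i}=\bigvee_{k=0}^{r}
 \bigl(T_k(\bB[i/\bot])\wedge\overline{C_{k+1}}\bigr).
\]
For each $k$ we have $C_k\seq B_i,T_k(\bB[i/\bot])$ by (\ref{split}), and
we are given $\ \seq_g C_{k+1},\overline{C_{k+1}}$. Hence
$C_k\seq_g C_{k+1},B_i,\overline{B_i}$. Chaining yields
$\ \seq_g B_i,\overline{B_i}$.

For each $k$ we also have $B_i,T_k(\bB[i/\bot])\seq C_{k+1}$, by (\ref{up})
and (\ref{split}). Cut this with $C_{k+1},\overline{C_{k+1}}\seq_g\ $, and
combine the results by $(\wedge\mathrm{L})$ and $(\vee\mathrm{L})$. This
yields $B_i,\overline{B_i}\seq_g\ $.

For a fixed $i$, each of the given derivations has been used at most once.
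\end{proof}

The next lemma is the main step. It handles $q^3$ variables using basic
sequents of order only~$q^2$.

\begin{lemma}\label{l:key}
Let $\Pi$ be an LK derivation of a monotone sequent $\Gamma\seq\Delta$ from
a set $\HH$ of monotone sequents. Assume that $\Pi$ has size $s$ and at
most $q^3$ variables. In time polynomial in $s+q$, one can construct a
tree-like MLK derivation of $\Gamma\seq\Delta$ from $\HH$ and instances of
basic sequents of order~$q^2$.
\end{lemma}

\begin{proof}
Call an object \emph{short} if it is constructed in time polynomial in
$s+q$. By Fact~\ref{f:tree} we may assume that $\Pi$ is tree-like and
short, with no new variables. (Any new variable can be replaced by~$\top$.)

\medskip
\emph{Step 1: two rounds of sorting.}
Add dummy variables if necessary, and arrange the variables in $q$ lists
$\bx^1,\dots,\bx^q$ of length~$r$. Put
\[
 y_{i,k}=T_k(\bx^i).
\]
For $1\le j\le q$, let $\bY^j$ be the list of length $r$ whose positions
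are the pairs $(i,t)$ with $1\le i\le q$ and $0\le t<q$, and whose entry at
$(i,t)$ is $y_{i,\,j+tq}$. Each $y_{i,k}$ with $1\le k\le r$ is an entry of
one of these lists. Put
\[
 z_{j,k}=T_k(\bY^j).
\]

The lists $\bY^j$ have nearly the same number of true entries. More
precisely, there are short derivations of
\begin{align}
 z_{j,k}&\seq z_{1,k} &&(1\le k\le r),\label{upper}\\
 z_{1,k+q}&\seq z_{j,k} &&(1\le k\le r-q).\label{lower}
\end{align}
For (\ref{upper}), note that $y_{i,j+tq}\seq y_{i,1+tq}$ by (\ref{sorted}),
and apply Lemma~\ref{l:mon}.

For (\ref{lower}), let $\bu$ be $\bY^1$ with $\top$ at the positions
$(i,0)$. Let $\bv$ have $y_{i,\,1+(t+1)q}$ at $(i,t)$ for $t<q-1$, and
$\bot$ at the positions $(i,q-1)$. Then $z_{1,k+q}\seq T_{k+q}(\bu)$ by
Lemma~\ref{l:mon}. The sequent $T_{k+q}(\bu)\seq T_k(\bv)$ is an instance
of (\ref{down}) with $d=q$. Finally, since $1+(t+1)q\ge j+tq$, each entry
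of $\bv$ implies the corresponding entry of $\bY^j$, by (\ref{sorted}). So
$T_k(\bv)\seq z_{j,k}$ by Lemma~\ref{l:mon}.

\medskip
\emph{Step 2: the guesses.}
For $0\le a\le r$, let $\bW^a$ list the formulas $z_{j,k}$ with
$1\le j\le q$ and $a-q<k\le a$. This list has exactly $r$ entries. (Those
with $k\le0$ are~$\top$.) For $0\le a,b\le r$, let $g=g(a,b)$ be the guess
with
\[
 \Gamma_g=\{z_{1,a},\ T_b(\bW^a)\},\qquad
 \Delta_g=\{z_{1,a+1},\ T_{b+1}(\bW^a)\}.
\]

We claim that every variable has a short $g$-complement. By
(\ref{sorted}), we can derive $\ \seq_g T_k(\bW^a)$ for $k\le b$ and
$T_k(\bW^a)\seq_g\ $ for $k>b$. So each $T_k(\bW^a)$ has a constant as a
$g$-complement. By Lemma~\ref{l:inv}, the entries of $\bW^a$ have short
$g$-complements. Now take any $z_{j,k}$ with $1\le k\le r$, and consider
three cases.
\begin{itemize}
\item[] \emph{Case 1}: $k>a$. By (\ref{upper}) and (\ref{sorted}) we have
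 $z_{j,k}\seq z_{1,a+1}$. So $\top$ is a $g$-complement.
\item[] \emph{Case 2}: $k\le a-q$. By (\ref{sorted}) and (\ref{lower}) we
 have $z_{1,a}\seq z_{j,k}$. So $\bot$ is a $g$-complement.
\item[] \emph{Case 3}: $a-q<k\le a$. Then $z_{j,k}$ is an entry of $\bW^a$.
\end{itemize}
Thus every $z_{j,k}$ has a short $g$-complement. Lemma~\ref{l:inv}, applied
to the lists $\bY^j$, gives $g$-complements for all $y_{i,k}$. Applied to
the lists $\bx^i$, it then gives a $g$-complement $\overline x$ for each
variable~$x$. We have composed the construction of Lemma~\ref{l:inv} only
three times, so all of these are short.

\medskip
\emph{Step 3: the reduct of $\Pi$ relative to a guess.}
Fix $g=g(a,b)$. For each formula $A$, define monotone formulas $A^+$ and
$A^-$ by
\[
\begin{array}{ll}
x^+=x, & x^-=\overline x,\\
\top^+=\bot^-=\top, & \bot^+=\top^-=\bot,\\
(\neg A)^+=A^-, & (\neg A)^-=A^+,\\
(A\wedge B)^+=A^+\wedge B^+,\quad & (A\wedge B)^-=A^-\vee B^-,\\
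(A\vee B)^+=A^+\vee B^+, & (A\vee B)^-=A^-\wedge B^-.
\end{array}
\]
For every $A$ in $\Pi$, the sequents
\begin{equation}\label{compl}
 \seq_g A^+,A^-\qquad\text{and}\qquad A^+,A^-\seq_g
\end{equation}
have short derivations. Indeed, each of them follows by a bounded number of
inferences from the corresponding sequents for the immediate subformulas of
$A$, each used once.

Replace each line $\Sigma\seq\Theta$ of $\Pi$ by $\Sigma^+\seq_g\Theta^+$.
Since $A^+=A$ for monotone $A$, members of $\HH$ become weakenings of
themselves. Axioms become weakenings of axioms. Inferences other than
$(\neg\mathrm{L})$ and $(\neg\mathrm{R})$ remain correct. Each negation
inference is replaced by a cut on $A^+$ with a fresh copy of one of the
derivations of (\ref{compl}). As $\Pi$ is tree-like, the result is a short
tree-like derivation of $\Gamma\seq_g\Delta$.

\medskip
\emph{Step 4: removing the guess.}
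For each $a$, chain the sequents $\Gamma\seq_{g(a,b)}\Delta$ over $b$,
along $T_0(\bW^a),\dots,T_{r+1}(\bW^a)$. This gives
$z_{1,a},\Gamma\seq\Delta,z_{1,a+1}$. Chaining over $a$ then gives
$\Gamma\seq\Delta$. Each of the $(r+1)^2$ derivations from Step~3 is used
once.
\end{proof}

\subsection{The recursion}

\begin{proof}[Proof of Theorem~\ref{t:mono}]
We first construct tree-like MLK proofs of the basic sequents themselves.
Choose a constant $m_0\ge 2$ such that
$\lceil m^{1/3}\rceil^2\le m^{3/4}$ for all $m>m_0$.

Up to renaming, there are finitely many basic sequents of order at
most~$m_0$. They are valid by Lemma~\ref{l:basic}, so they have cut-free
tree-like proofs, and such proofs are monotone. Let $K$ bound their sizes.

Now take a basic sequent of order $m>m_0$. It has at most $m$ variables. In
the LK proof given by Lemma~\ref{l:basic}, replace all other variables
by~$\top$. Apply Lemma~\ref{l:key} with $q=\lceil m^{1/3}\rceil$ and empty
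$\HH$. For an absolute constant $c$, we obtain a tree-like MLK derivation
of size at most $m^c$. Its hypotheses are instances of basic sequents of
order $q^2\le m^{3/4}$, under substitutions of formulas of size at
most~$m^c$. For each line that is such a hypothesis, recursively construct
a proof of the basic sequent, apply the substitution to it, and insert the
result.

Let $S(m)$ be the largest size of a proof so obtained for order~$m$. There
are at most $m^c$ insertions, and a substitution multiplies size by at
most~$m^c$. Hence, with $C=2c+1$,
\[
 S(m)\le m^c+m^{2c}S(q^2)\le m^{C}S(q^2).
\]
It follows by induction that $S(m)\le Km^{4C}$, because
\[
 m^C\cdot K\,(m^{3/4})^{4C}=Km^{4C}.
\]
The construction makes at most $m^c$ recursive calls of order at most
$m^{3/4}$. Since $S$ is polynomially bounded, the rest of its work takes
polynomial time. The same calculation therefore bounds its running time by
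a polynomial.

Finally, let $\Pi$ be any LK derivation, of size $s\ge2$, of a monotone
sequent from~$\HH$. Apply Lemma~\ref{l:key} with $q=s$, and insert proofs
for the instances of basic sequents as above.
\end{proof}

\section{Equivalent Transformations of Formulas}\label{sec:use}

As a first application, consider the pigeonhole principle in the form
\[
 \bigwedge_{i\le n+1}\ \bigvee_{j\le n}p_{ij}\ \seq\
 \bigvee_{j\le n}\ \bigvee_{i<i'\le n+1}(p_{ij}\wedge p_{i'j}).
\]
Buss \cite{bus87} gave classical proofs of it of polynomial size. So by
Theorem~\ref{t:mono} it has tree-like MLK proofs of polynomial size. The
earlier tree-like monotone proofs are quasipolynomial \cite{agg01,das14}.

Next we turn derivations into chains of replacements. An \emph{$\HH$-step}
replaces one occurrence of a subformula, using one of the following in
either direction:
\begin{itemize}
\item an instance of an axiom of bounded distributive lattices, or
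\item an identity
 $\bigwedge\Gamma=\bigwedge\Gamma\wedge\bigvee\Delta$, where
 $\Gamma\seq\Delta$ belongs to~$\HH$.
\end{itemize}

\begin{theorem}\label{t:rewrite}
Let $A$, $B$ and the members of $\HH$ be monotone. From an LK derivation of
$A\seq B$ from $\HH$, one can construct in polynomial time a chain of
$\HH$-steps from $A$ to $A\wedge B$. From LK derivations of both $A\seq B$
and $B\seq A$, one can so construct a chain from $A$ to~$B$.
\end{theorem}

\begin{proof}
By Theorem~\ref{t:mono} we may assume that the derivation is monotone and
tree-like. For each line, we construct a chain from the conjunction of its
left side to that conjunction conjoined with the disjunction of its right
side. This is immediate for axioms and hypotheses.

For the rules, let $\gamma,\gamma',\delta,\delta'$ stand for
$\bigwedge\Gamma,\bigwedge\Gamma',\bigvee\Delta,\bigvee\Delta'$. Write
$\leadsto$ for a use of the chain for a premise. Write $\approx$ for a
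fixed lattice identity, combined with polynomially many rearrangements by
associativity, commutativity and idempotence. The rules
$(\wedge\mathrm{L})$ and $(\vee\mathrm{R})$ need only rearrangement.
Weakening, cut, $(\wedge\mathrm{R})$ and $(\vee\mathrm{L})$, with $D$ and
$E$ as the active formulas, are handled as follows.
\begin{align*}
\gamma\wedge\gamma'
 &\approx(\gamma\vee(\gamma\wedge\delta'))\wedge\gamma'
 \leadsto((\gamma\wedge\delta)\vee(\gamma\wedge\delta'))\wedge\gamma'
 \approx\gamma\wedge\gamma'\wedge(\delta\vee\delta')\\
\gamma
 &\leadsto\gamma\wedge(D\vee\delta)
 \approx(\gamma\wedge D)\vee(\gamma\wedge\delta)
 \leadsto(\gamma\wedge D\wedge\delta)\vee(\gamma\wedge\delta)
 \approx\gamma\wedge\delta\\
\gamma
 &\leadsto\gamma\wedge(D\vee\delta)
 \leadsto\gamma\wedge(E\vee\delta)\wedge(D\vee\delta)
 \approx\gamma\wedge((D\wedge E)\vee\delta)\\
\gamma\wedge(D\vee E)
 &\approx(\gamma\wedge D)\vee(\gamma\wedge E)
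 \leadsto\leadsto(\gamma\wedge D\wedge\delta)\vee(\gamma\wedge E\wedge\delta)
 \approx\gamma\wedge(D\vee E)\wedge\delta
\end{align*}
The chain for each premise is used once, inside a context of size linear in
the size of the inference. So both the number of steps and the size of the
formulas are polynomial.

For the second claim, go from $A$ to $A\wedge B$, commute, and follow the
chain from $B$ to $B\wedge A$ backward.
\end{proof}

Turner \cite{tur03} calls nested formulas $F$ and $G$ equivalent relative
to $P$ if $F^Y$ and $G^Y$ have the same value in $X$ for every SE-model
$(X,Y)$ of~$P$. He shows that in the presence of $P$, one may be replaced
by the other without affecting strong equivalence. We can now say that a
few simple replacements of this kind efficiently generate all the others.

\begin{corollary}
Suppose we are given LK proofs of $\pl(P),G^h\seq F^h$ and
$\pl(P),F^h\seq G^h$. In polynomial time we can construct a chain of
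replacements from $F$ to $G$, each using a lattice axiom or the identity
for a sequent of the table in Section~\ref{sec:se}, with $\nf H$ in place
of~$e_H$. Consecutive formulas of the chain are equivalent relative to~$P$.
\end{corollary}

\begin{proof}
The proof of Theorem~\ref{t:se} gives LK derivations of
$G^\circ\seq F^\circ$ and $F^\circ\seq G^\circ$ from the table. Apply
Theorem~\ref{t:rewrite}, and substitute $\nf H$ for~$e_H$. The resulting
sequents of the table are derivable from $P$ in NLK. So $P$ entails them,
and the corresponding identities are equivalences relative to~$P$.
\end{proof}

Our last application concerns the deep inference system SKSg, which is
polynomially equivalent to LK \cite{bg09}. Let $A(\mathbf p,\neg\mathbf p)$
be a tautology in negation normal form. An LK proof of it yields, by
monotonicity, an LK proof of the monotone sequent
\[
 \bigwedge_i(p_i\vee p_i^*)\seq A(\mathbf p,\mathbf p^*),
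\]
where the $p_i^*$ are new variables. Apply Theorem~\ref{t:rewrite} and
substitute $\neg p_i$ for~$p_i^*$. The first formula of the chain is
obtained by the identity rule, and the last gives $A$ by coweakening. Each
lattice axiom is simulated, in either direction, by a bounded number of
uses of switch, contraction, weakening, cocontraction and coweakening.
Hence \emph{every SKSg proof can be converted in polynomial time into an
SKSg proof without cut}. The previous bound was quasipolynomial
\cite{jer09,bggp16}.

\section{Comparison with Earlier Simulations}\label{sec:compare}

Like the simulations in \cite{agp02}, ours needs monotone proofs of facts
about threshold formulas. The simple divide-and-conquer formulas used there
have such proofs, but the formulas have quasipolynomial size. The formulas
of Fact~\ref{f:thr} are small, but their proofs use negation. The
conditional result of \cite{agp02} removes that negation inductively, using
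the facts for fewer variables polynomially many times at each stage.

When lines can be reused, the costs of the stages add. In a tree they
multiply. Even a recursion that halved the number of variables would give
$S(m)\le m^CS(m/2)$, and so only $m^{O(\log m)}$. Lemma~\ref{l:key} instead
reduces the \emph{logarithm} of the number of variables by a constant
factor, and the exponents then form a convergent geometric series.

Columnsort is used only to organize proofs. Applying it recursively to
define the threshold formulas would not keep them small. At each stage we
therefore return to the formulas of Fact~\ref{f:thr}, and only finished
proofs of basic sequents are passed from one stage to the next.

The results have limits. They compare proof systems, and do not show that
every strong equivalence has a short derivation. The degree of the
polynomial is large, since it inherits the constants of the sorting network
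in \cite{aks83}. And the deep inference proofs of Section~\ref{sec:use} use
cocontraction. Our argument does not decide whether that rule, too, can be
eliminated at polynomial cost.

\end{document}
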